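\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype,hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[The iterated logarithm for harmonic measure]{A law of the iterated logarithm for harmonic measure in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge3$, and let $d_n$ be the supremum of the Hausdorff dimension of harmonic measure over all domains in $\R^n$. We show that this supremum is attained, and that nevertheless every harmonic measure in $\R^n$ is singular with respect to $\HH^{d_n}$. More precisely, consider the gauge
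\[
r^{d_n}\exp\Bigl(c\sqrt{\log\tfrac1r\,\log\log\log\tfrac1r}\Bigr).
\]
If $c>0$ is small, the harmonic measure of every domain is singular with respect to the corresponding Hausdorff measure. If $c$ is large, there is a Cantor set whose harmonic measure is absolutely continuous with respect to it.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be a domain with non-polar complement. The harmonic measure $\omega=\omega_\Omega^p$ with pole at $p\in\Omega$ is the measure on $\partial\Omega$ for which $\int f\,d\omega$ is the value at $p$ of the Perron solution of the Dirichlet problem with data $f$. If $\Omega$ is unbounded, we disregard any mass at infinity. The null sets of $\omega$ do not depend on $p$, and so neither does its dimension
\[
\dim_\HH\omega=\inf\{\dim_\HH F:\ F\text{ is Borel and }\omega(F^c)=0\}.
\]

A basic problem is to determine how large a set may be needed to carry $\omega$. In the plane the answer is known. Makarov \cite{Mak} proved that $\dim_\HH\omega=1$ for simply connected domains. His law of the iterated logarithm adds that, for such domains, $\omega$ is absolutely continuous with respect to the Hausdorff measure with gauge $re^{C\psi(r)}$, where
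\[
\psi(r)=\sqrt{\log\tfrac1r\,\log\log\log\tfrac1r},
\]
and that this is sharp up to the value of $C$. For arbitrary planar domains, Jones and Wolff \cite{JW} proved that $\dim_\HH\omega\le1$. Wolff \cite{W93} then obtained the endpoint result: $\omega$ is carried by a set of $\sigma$-finite length. The disk shows that this cannot be improved.

In higher dimensions the role of the exponent $1$ is played by
\[
d_n=\sup\{\dim_\HH\omega_\Omega:\ \Omega\subset\R^n\}.
\]
Bourgain \cite{Bou} proved that $d_n<n$, and Wolff's snowflakes \cite{W95,LVV} show that $d_n>n-1$ for $n\ge3$. The upper bound has been much improved recently. After the work of Albert, Badger and Genschaw \cite{ABG}, it was shown by Colbrook and Sadeghi \cite{CS}, and independently by Badger and Jain \cite{BJ}, that $d_n<n-1+e^{-2}$. In \cite{CS} the problem is first reduced to self-similar sets. In \cite{BJ}, $d_n$ is expressed as an attained maximum over invariant distributions of subharmonic functions, and it is pointed out that attainment by a domain is a separate question. These results concern the exponent only. They do not provide a counterpart of Wolff's endpoint theorem.

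The endpoint problem depends on the fluctuations of the ratios $\omega(B(x,r))/r^s$. Below codimension one, these ratios can stay bounded above and below. David, Jeznach and Julia \cite{DJJ} constructed $s$-Ahlfors regular Cantor sets with $\omega\simeq\HH^s$ for small $s$. Cai, Jeznach and Tolsa reached the sharp range $s<1/2$ on a line \cite{CJT1}, and all $s<1$ in the plane \cite{CJT2}. Above codimension one some fluctuation is forced; see Azzam and Mourgoglou \cite{AM}, Azzam \cite{Az}, and Lloret and Tolsa \cite{LT}. Our main result gives its exact order at the extremal exponent. For $c>0$ and small $r$, write
\[
\varphi_c(r)=r^{d_n}e^{c\psi(r)},
\]
and let $\HH^{\varphi_c}$ be the Hausdorff measure with this gauge.

\begin{theorem}\label{thm:main}
For every $n\ge3$ there are constants $0<c<C$, depending only on $n$, with the following properties.
\begin{enumerate}
\item[(a)] The harmonic measure of every domain in $\R^n$ is carried by a Borel set $F$ with $\HH^{\varphi_c}(F)=0$.
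\item[(b)] There is a non-polar, totally disconnected compact set $K\subset\R^n$ such that the harmonic measure of $\R^n\setminus K$ vanishes on every Borel set $F$ with $\HH^{\varphi_C}(F)=0$.
\end{enumerate}
\end{theorem}

Since $r^{d_n}\le\varphi_c(r)\le\varphi_C(r)\le r^s$ for $s<d_n$ and small $r$, we obtain:

\begin{corollary}
Let $n\ge3$. There is a domain in $\R^n$ with $\dim_\HH\omega=d_n$, but $\omega\perp\HH^{d_n}$ for every domain. A domain with $\omega\ll\HH^s$ exists if and only if $s<d_n$.
\end{corollary}

Part (a) involves no topological or capacitary assumption on the domain. It is false for $n=2$, and the strict inequality $d_n>n-1$ is essential to its proof. We do not determine the value of $d_n$, which remains open. Theorem \ref{thm:main} identifies the sharp gauge in terms of that number, up to the constant in the exponential.

\subsection{Idea of the proof}

Since $d_n$ is unknown, the only way to use it is through its extremality. We do this with \emph{generators}. These are nonnegative subharmonic functions which agree with the Green function of the exterior of a ball near infinity, and with rescaled copies of it, called \emph{wells}, on disjoint balls carrying all the Riesz mass. A generator can be substituted into a well with no error at all. Iterating, we find that the masses $m_j$ and radii $\rho_j$ of the wells must satisfy
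\begin{equation}\label{eq:intro}
\sum_jm_j\log\frac{m_j}{\rho_j^{d_n}}\ge0,
\end{equation}
for otherwise some harmonic measure would have dimension larger than $d_n$.

The main step is to turn a piece of an arbitrary Green function, stopped at an arbitrary stopping time, into a generator. The cost in \eqref{eq:intro} is bounded, however many scales the piece spans. As a consequence, a suitable version of $\log(\omega(B(x,r))/r^{d_n})$ stays within a bounded distance of a submartingale. Since $d_n>n-1$, Hopf's lemma shows that this submartingale has a definite drift or a definite variance, and part (a) follows. For part (b) we select, in almost extremal domains, long ranges of scales on which the total drift is bounded. We turn them into generators and concatenate these.

Several ingredients have precedents. Testing a universal exponent on iterated configurations is the fractal approximation of Carleson and Jones \cite{CJ}, and the reduction in \cite{CS} is of this kind. Prescribing the masses in a Cantor construction while arranging that the potential be constant is the approach of \cite{DJJ,CJT1}. General nonnegative subharmonic functions replace Green functions also in \cite{BJ}. Our submartingale is a Snell envelope, used much as sub-actions are used in ergodic optimization. Arguments with a touching ball appear in \cite{AM,Az}. The passage from positive variance to singularity goes back to \cite{Mak} and to Przytycki, Urba\'nski and Zdunik \cite{PUZ}.

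\subsection{Notation and conventions}

Throughout, $n\ge3$ is fixed, and
\[
d=d_n,\qquad a=d-(n-2)\in(1,2].
\]
Constants $c,C$, and those implicit in $\lesssim$ and $\simeq$, depend only on $n$ unless stated otherwise, and may change from line to line. Balls $B(x,r)$ are open, and $tB$ is the concentric dilate of $B$. We write $|\mu|$ for the total mass of a measure $\mu$, and
\[
U^\mu(x)=\int|x-y|^{2-n}\,d\mu(y),\qquad \Phi(x)=\max(1-|x|^{2-n},0).
\]
Riesz measures are normalized so that $-U^\mu$ has Riesz measure $\mu$. Thus $\Phi=1-U^\sigma$, where $\sigma$ is the uniform probability measure on the unit sphere. We refer to \cite{La} for classical potential theory.

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains standard facts about potentials and martingales.

Section \ref{sec:basic} introduces generators and proves \eqref{eq:intro}.

Section \ref{sec:wells} shows how to convert all the Riesz mass in an open set into wells.

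Section \ref{sec:cells} applies this to the cells of a David--Mattila lattice; see Lemma \ref{lem:cellgen}.

Section \ref{sec:sub} constructs the submartingale and proves part (a) of Theorem \ref{thm:main}. Part (b) is proved in Section \ref{sec:main}.

\subsection{AI Disclosure}
This paper, including its proofs, was written by an AI system.

\section{Potentials and preliminary estimates}\label{sec:prelim}

Let $\UU$ be the class of nonnegative functions $u=\kappa-U^\mu$, where $\kappa$ is a constant and $\mu\ne0$ is a finite measure with compact support. By Liouville's theorem, these are the bounded, nonconstant, nonnegative subharmonic functions on $\R^n$ which are harmonic near infinity. The mean of $u$ over $\partial B(x,r)$ is
\begin{equation}\label{eq:jensen}
\bar u(x,r)=\kappa-\int\min(|x-y|^{2-n},r^{2-n})\,d\mu(y)
=u(x)+(n-2)\int_0^r\frac{\mu(B(x,t))}{t^{n-1}}\,dt .
\end{equation}
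It is continuous in $x$ and nondecreasing in $r$. Since $u\ge0$, the Poisson formula gives
\begin{equation}\label{eq:poisson}
\sup_{B(x,9r/10)}u\lesssim\bar u(x,r).
\end{equation}
We shall also use that an inequality between subharmonic functions which holds almost everywhere in an open set holds everywhere in that set.

\begin{lemma}[Localization]\label{lem:local}
There is $\kappa_0=\kappa_0(n)$ such that, if $u$ is subharmonic in $B(0,30)$ and $0\le u\le1$, then
\[
v=\begin{cases}\max(u,\kappa_0\Phi(\cdot/29))&\text{in }B(0,30),\\ \kappa_0\Phi(\cdot/29)&\text{elsewhere}\end{cases}
\]
belongs to $\UU$ and equals $u$ in $B(0,29)$. Consequently, for every domain $\Omega$ and $z\in\partial\Omega$, there are a ball $B$ centered at $z$ and a function in $\UU$ which vanishes $\omega$-a.e.\ in $B$ and whose Riesz measure equals $\omega$ in $B$.
\end{lemma}

\begin{proof}
Choose $\kappa_0$ so that $\kappa_0\Phi(x/29)=2$ for $|x|=30$. The two definitions of $v$ then agree near that sphere, and the first assertion follows. For the second, apply the first, after rescaling, to the Green function $|x-p|^{2-n}-U^\omega(x)$. This function is nonnegative, is subharmonic off $p$, and vanishes quasi-everywhere on $\partial\Omega$, hence $\omega$-a.e.
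\end{proof}

For a compact set $F$, let $e_F$ be its equilibrium measure. It is the unique measure on $F$ whose potential is bounded and equal to $1$ quasi-everywhere on $F$.

\begin{lemma}\label{lem:bal}
Let $F$ be compact, and let $\nu$ be a finite measure with $U^\nu\le1$ everywhere and $U^\nu=1$ quasi-everywhere on $F$. Then
\[
e_F\ge\nu|_F\qquad\text{and}\qquad|e_F|\le|\nu|.
\]
Moreover, $e_F$ has the same null sets as the harmonic measure of the unbounded component of $\R^n\setminus F$.
\end{lemma}

\begin{proof}
Add to $\nu|_F$ the balayage of $\nu|_{F^c}$ onto $F$. The resulting measure has mass at most $|\nu|$, and its potential is at most $1$, with equality quasi-everywhere on $F$. So it equals $e_F$. If we take for $\nu$ the equilibrium measure of a large closed ball, this identity reads $e_F=\int\omega^y\,d\nu(y)$. The last assertion now follows from Harnack's inequality.
\end{proof}

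\begin{lemma}[Two facts about martingales]\label{lem:mart}
Let $(\FF_k)$ be a filtration.
\begin{enumerate}
\item[(i)] Let $\tau\ge1$ be an integer. If $\eta_j$ is $\FF_{j+\tau}$-measurable and $\sup_j\E\eta_j^2<\infty$, then almost surely
\[
\sum_{j<k}\bigl(\eta_j-\E[\eta_j\mid\FF_j]\bigr)=o(k).
\]
\item[(ii)] Let $M_k$ be a martingale with $M_0=0$ whose increments have uniformly bounded conditional fourth moments, and let $V_k=\sum_{j<k}\E[(M_{j+1}-M_j)^2\mid\FF_j]$. Almost surely on the event $\liminf V_k/k>0$,
\[
\limsup_{k\to\infty}\frac{M_k}{\sqrt{2V_k\log\log V_k}}=1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both facts are classical; see \cite{HH}. For (i), apply the strong law for martingale differences in each residue class modulo $\tau$. For (ii), Skorokhod embedding, applied one step at a time, represents $M_k$ as a Brownian motion at times $t_k$. The increments of $t_k$ have conditional means $V_{k+1}-V_k$ and bounded second moments. By (i), $t_k=V_k+o(k)$, so $t_k\to\infty$ and $t_{k+1}/t_k\to1$ on the given event. By Strassen's theorem \cite{St}, almost surely the Brownian law of the iterated logarithm holds along every such sequence of times.
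\end{proof}

\section{The basic construction}\label{sec:basic}

We say that $u$ has a \emph{well} in the ball $B(x,2\rho)$ if $u=h\,\Phi((\cdot-x)/\rho)$ there, for some $h>0$. We call $h$ the height of the well, $\rho$ its radius, and
\[
m=h\rho^{n-2}
\]
its mass. The Riesz measure of $u$ in this ball is uniformly distributed on $\partial B(x,\rho)$ and has mass $m$. Note that
\begin{equation}\label{eq:X}
\log\frac m{\rho^d}=\log\frac h{\rho^a}=\frac d{n-2}\log h-\frac a{n-2}\log m.
\end{equation}

A \emph{generator} is a function $g\in\UU$, equal to $\Phi$ for $|x|>3/2$, together with a finite or countable family of wells of $g$ in balls $B(x_j,2\rho_j)$. We require that the closures of these balls be disjoint and contained in $B(0,3/2)$, and that the masses satisfy $\sum_jm_j=1$. Thus the wells carry the whole Riesz measure of $g$.

Clearly $\rho_j\le3/4$. By the maximum principle, the heights satisfy
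\begin{equation}\label{eq:height}
h_j\le\frac{1-(3/2)^{2-n}}{1-2^{2-n}}<1.
\end{equation}
Choosing the index $j$ with probability $m_j$, we obtain two random variables,
\[
X=\log\frac{m_j}{\rho_j^d},\qquad T=\log\frac1{\rho_j}.
\]
By \eqref{eq:height}, $0<T\le\log(1/m_j)$.

Let $g_1,g_2,\dots$ be generators. For a word $w=j_1\cdots j_k$, where $j_i$ is an index of $g_i$, let $f_w=f_{j_1}\circ\cdots\circ f_{j_k}$, with $f_j(x)=x_j+\rho_jx$. Let $m_w,\rho_w,h_w$ be the corresponding products, and put $B_w=f_w(B(0,2))$. Every infinite word determines one point of
\[
E=\bigcap_{k\ge1}\bigcup_{|w|=k}B_w.
\]
Choose the indices independently, and let $\nu$ be the distribution of the resulting point, so that $\nu(B_w)=m_w$. Write $X_k,T_k$ for the variables attached to $g_k$, and $t_k=T_1+\dots+T_k$.

\begin{lemma}\label{lem:iterate}
We have $U^\nu\le1$ on $\R^n$ and $U^\nu=1$ on $E$. If $x\in E$ and $t_k\le\log\frac1{2r}\le t_{k+1}$, then
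\begin{equation}\label{eq:density}
\log\frac{\nu(B(x,r))}{r^d}\le X_1+\dots+X_k+d\,(T_{k+1}+1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu_k=\sum_{|w|=k}m_w(f_w)_*\sigma$ and $u_k=1-U^{\nu_k}$, so that $u_0=\Phi$. By scaling,
\[
u_{k+1}-u_k=\sum_{|w|=k}h_w\,(g_{k+1}-\Phi)\circ f_w^{-1},
\]
and the term indexed by $w$ vanishes outside $f_w(\overline B(0,3/2))$. It follows by induction that, for $|w|=k$,
\[
u_k=h_w\,\Phi\circ f_w^{-1}\quad\text{and}\quad u_{k+1}=h_w\,g_{k+1}\circ f_w^{-1}\quad\text{in }B_w,
\]
and that all the $u_k$ are nonnegative. For $l\ge k$ we have $u_l=u_k$ in $B_w\setminus f_w(\overline B(0,3/2))$. Hence $u_l\le h_w$ in $B_w$, by the maximum principle.

Since $\nu_k\to\nu$ weakly, $u_k\to1-U^\nu$ in $L^1_{\rm loc}$. Thus $1-U^\nu\ge0$ everywhere, and $1-U^\nu\le h_w$ in $B_w$. By \eqref{eq:height}, $U^\nu=1$ on $E$.

Finally, if $x\in E\cap B_w$ and $|w|=k$, then $x\in f_w(B(0,3/2))$, and so $B(x,\rho_w/2)\subset B_w$. For $r$ as in the statement, this gives $\nu(B(x,r))\le m_w$, while $r\ge\rho_we^{-T_{k+1}}/2$. This proves \eqref{eq:density}.
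\end{proof}

\begin{lemma}[Extremality of $d$]\label{lem:extremal}
If a generator satisfies $\sum_jm_j\log(1/m_j)<\infty$, then $\E X\ge0$.
\end{lemma}

\begin{proof}
The hypothesis makes $T$ and $X$ integrable. Suppose that $\E X<0$, and use this generator at every step. By \eqref{eq:density} and the law of large numbers,
\[
\liminf_{r\to0}\frac{\log\nu(B(x,r))}{\log r}\ge d-\frac{\E X}{\E T}>d\qquad\text{for $\nu$-a.e. }x.
\]
So $\nu$ vanishes on all Borel sets of dimension at most $d$. Take a compact set $F\subset E$ with $\nu(F)>0$. By Lemmas \ref{lem:iterate} and \ref{lem:bal}, $\nu|_F$ is absolutely continuous with respect to a harmonic measure. Hence it is carried by a set of dimension at most $d$, which is a contradiction.
\end{proof}

\section{Converting Riesz mass into wells}\label{sec:wells}

We first convert a fixed fraction of the mass in one ball.

\begin{lemma}[One well]\label{lem:well}
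There is $c_1=c_1(n)\in(0,1)$ with the following property. Let $u\in\UU$ have Riesz measure $\mu$, and let $B=B(z,r)$ satisfy $\mu(B)>0$. Then there is $u'\in\UU$, equal to $u$ outside $7B$, with Riesz measure
\[
\mu|_{B^c}+\nu^0+\nu^1+\nu^2,\qquad|\nu^0|+|\nu^1|+|\nu^2|=\mu(B).
\]
Here $\nu^0$ is the Riesz measure of a well of $u'$ with center $z$, radius $\rho\le r/64$ and mass $c_1\mu(B)$. The measure $\nu^1$ is carried by $7B\setminus B$, and $\nu^2$ is carried by $\{4\rho\le|x-z|\le32\rho\}$.
\end{lemma}

\begin{proof}
We may assume that $B=B(0,1)$. Write $u=\kappa-U^\mu$, $\mu_0=\mu|_B$ and $m=|\mu_0|$. Let $\beta$ and $\beta'$ be the uniform probability measures on $\{2<|x|<6\}$ and $\{3<|x|<4\}$, respectively. The measure $\mu_0*\beta$ is carried by $\{1<|x|<7\}$ and has constant density $cm$ on $\{3<|x|<4\}$. So for a small dimensional constant $\varepsilon>0$,
\[
\nu^1=\mu_0*\beta-\varepsilon m\beta'\ge0.
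\]
Define
\[
H=\kappa-U^{\mu-\mu_0+\nu^1}=u+(U^{\mu_0}-U^{\mu_0*\beta})+\varepsilon mU^{\beta'},\qquad v=H-\varepsilon m|x|^{2-n}.
\]
The function $v$ is subharmonic, and $H$ is harmonic in $B$. By Newton's theorem, $|x|^{2-n}-U^\beta(x)$ is nonnegative, vanishes for $|x|\ge6$, and is at least some $c_0>0$ for $|x|\le5$. Therefore
\[
H\ge c_0m\ \text{ for }|x|\le4,\qquad v\ge u\ \text{ for }|x|\ge4,\qquad v=u\ \text{ for }|x|\ge7.
\]

Put $t=H(0)$. By Harnack's inequality there is $r_0=r_0(n)<1/2$ such that $|H-t|\le t/4$ for $|x|\le r_0$. We require also that $\varepsilon\le c_0(r_0/4)^{n-2}$, and define $s$ by $s^{n-2}=\varepsilon m/t$. Then $4s\le r_0$, and
\[
v<0\ \text{ for }|x|\le s/2,\qquad v\ge t/2\ \text{ for }4s\le|x|\le r_0,\qquad v\ge0\ \text{ for }|x|\ge r_0.
\]
Set $\rho=s/8$. Let $u'=\max(v,\frac t4\Phi(\cdot/\rho))$ in $B(0,4s)$, and $u'=v$ elsewhere. The definitions agree near $|x|=4s$, so $u'\in\UU$. In $B(0,4\rho)$ we have $u'=\frac t4\Phi(\cdot/\rho)$, which gives a well of mass $\frac14 8^{2-n}\varepsilon m$. Let $\nu^2$ be the rest of the Riesz measure of $u'$ in $B(0,4s)$. The total mass is unchanged because $u'=u$ near infinity.
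\end{proof}

We now repeat this operation until no other mass is left. The important point is that the mass is not split too much in the process.

\begin{lemma}[Complete conversion]\label{lem:convert}
There is $q=q(n)\in(0,1)$ with the following property. Let $u\in\UU$ have Riesz measure $\mu$. Let $O$ be an open subset of a ball of radius $R$, and suppose that
\begin{equation}\label{eq:smallO}
\mu(\{x\in O:\dist(x,O^c)<tR\})\le\Lambda t^{1/2}\qquad\text{for all }t>0.
\end{equation}
Then there is $u'\in\UU$, equal to $u$ a.e.\ outside $O$, whose Riesz measure is the sum of $\mu|_{O^c}$ and of the Riesz measures of a family of wells of $u'$. The closed balls of these wells are disjoint and lie in $O$, and
\[
\sum_jm_j=\mu(O),\qquad\sum_jm_j^q\lesssim\Lambda^q,\qquad h_j\le2\sup_Ou.
\]
\end{lemma}

\begin{proof}
Let $\mathcal W(O)$ be the partition of $O$ into the maximal half-open dyadic cubes $P$ with $\dist(P,O^c)\ge10\diam P$, and put
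\[
\Sigma(\mu,O)=\sum_{P\in\mathcal W(O)}\mu(P)^q.
\]
There are at most $C2^{in}$ such cubes of diameter about $2^{-i}R$, and by \eqref{eq:smallO} their total mass is at most $C\Lambda2^{-i/2}$. If $n(1-q)<q/2$, H\"older's inequality gives
\begin{equation}\label{eq:Sigma0}
\Sigma(\mu,O)\lesssim\sum_{i\ge0}2^{in(1-q)}2^{-iq/2}\Lambda^q\lesssim\Lambda^q.
\end{equation}

We describe one round of the construction. Let $B_P$ be the ball concentric with $P$ of radius $\diam P$. On $8B_P$ the distance to $O^c$ is comparable to $\diam P$. So $\mathcal W(O)$ splits into $N_1=N_1(n)$ classes, in each of which the balls $8B_P$ are disjoint. Let $\mathcal C$ consist of the cubes of positive mass in the class which contributes most to $\Sigma(\mu,O)$. Apply Lemma \ref{lem:well} in all the balls $B_I$, $I\in\mathcal C$. This gives a function $u_1\in\UU$ with Riesz measure $\mu_1$. It equals $u$ outside $O$, and $\sup_Ou_1\le\sup_Ou$ by the maximum principle. The new wells satisfy
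\begin{equation}\label{eq:newwells}
\sum m_j^q\le\sum_{I\in\mathcal C}\mu(B_I)^q\lesssim\Sigma(\mu,O).
\end{equation}
Let $O_1$ be obtained from $O$ by removing the closed balls of these wells. It is open, because they form a locally finite family in $O$.

We have $\mu_1|_{O_1}=\sum_{P\in\mathcal W(O)}\nu_P$, where
\[
\nu_P=\mu|_{P\setminus\bigcup_{I\in\mathcal C}B_I}+\sum_{I\in\mathcal C}\frac{\mu(P\cap B_I)}{\mu(B_I)}\,(\nu_I^1+\nu_I^2).
\]
Always $|\nu_P|\le\mu(P)$, and $|\nu_P|=(1-c_1)\mu(P)$ if $P\in\mathcal C$.

We claim that each $\nu_P$ is carried by at most $N_2=N_2(n)$ cubes of $\mathcal W(O_1)$. Only boundedly many $I$ contribute to $\nu_P$, and all of them have size comparable to that of $P$. The removed balls lie in the balls $\frac12B_I$. So at points of $O$ outside $\bigcup_{I\in\mathcal C}B_I$, the distances to $O^c$ and to $O_1^c$ are comparable. This takes care of the first term and of the measures $\nu_I^1$. If $\rho_I$ is the radius of the well in $B_I$, then $\nu_I^2$ is carried by a set of diameter $64\rho_I$ which is at distance at least $2\rho_I$ from $O_1^c$. The claim follows.

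By subadditivity of $t\mapsto t^q$ and H\"older's inequality,
\[
\Sigma(\mu_1,O_1)\le N_2^{1-q}\sum_P|\nu_P|^q\le N_2^{1-q}\Bigl(1-\frac{1-(1-c_1)^q}{N_1}\Bigr)\Sigma(\mu,O).
\]
As $q\to1$, the factor on the right tends to $1-c_1/N_1$. Fix $q$ so close to $1$ that this factor is less than $1$ and \eqref{eq:Sigma0} holds.

Now repeat the round with $u_1$ and $O_1$, and so on. Wells which have already been created are never changed. The quantities $\Sigma(\mu_k,O_k)$ decay geometrically, so \eqref{eq:Sigma0} and \eqref{eq:newwells} give $\sum_jm_j^q\lesssim\Lambda^q$ for the family of all wells. Since $\mu_k(O_k)^q\le\Sigma(\mu_k,O_k)\to0$, the measures $\mu_k$ converge in total variation to the measure described in the statement. Hence $u_k$ converges in $L^1_{\rm loc}$ to a function $u'\in\UU$ which has all these wells and equals $u$ a.e.\ outside $O$. Finally, $h_j(1-2^{2-n})\le\sup_Ou$.
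\end{proof}

\section{Estimates on David--Mattila cells}\label{sec:cells}

In this section and the next we fix $u\in\UU$, with Riesz measure $\mu$ and $W=\operatorname{supp}\mu$. No constant will depend on $u$. We use the following lattice from \cite[Theorem 3.2]{DM}; it is also stated in this form in \cite{AHM}.

\begin{theorem}[David--Mattila]\label{thm:DM}
Let $C_0>1$ and $A_0>5000C_0$. There are partitions $\mathcal D_k$, $k\ge0$, of $W$ into Borel sets, each refining the preceding one, such that the following holds for $Q\in\mathcal D_k$.
\begin{enumerate}
\item There is a ball $B(Q)=B(z_Q,r(Q))$ with $z_Q\in W$, $A_0^{-k}\le r(Q)\le C_0A_0^{-k}$, and $W\cap B(Q)\subset Q\subset28B(Q)$. The balls $5B(Q)$, $Q\in\mathcal D_k$, are disjoint.
\item For each integer $l\ge0$, the set
\[
\{x\in Q:\dist(x,W\setminus Q)<A_0^{-k-l}\}\cup\{x\in W\setminus Q:\dist(x,Q)<A_0^{-k-l}\}
\]
has measure at most $(C(n)^{-1}C_0^{-3n-1}A_0)^{-l}\mu(90B(Q))$.
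\item Either $Q$ is doubling, in the sense that $\mu(100B(Q))\le C_0\mu(B(Q))$, or else $\mu(100B(Q))\le C_0^{-l}\mu(100^{l+1}B(Q))$ for all $l\ge1$ with $100^l\le C_0$.
\end{enumerate}
\end{theorem}

Fix $C_0=100^l$, where $l\ge(n+1)(6n+4)$ is so large that $C_0\ge C(n)$, and take $A_0=C_0^{6n+4}$. If $R\in\mathcal D_k$ is not doubling and $\widehat R\in\mathcal D_{k-1}$ contains it, then $100^{l+1}B(R)\subset100B(\widehat R)$, and so
\begin{equation}\label{eq:nondoubling}
\mu(100B(R))\le A_0^{-n-1}\mu(100B(\widehat R)).
\end{equation}

By a \emph{cell} we mean a doubling member of some $\mathcal D_k$, labelled by its level $k$. The \emph{children} of a cell $Q$ are the maximal cells of higher level contained in $Q$. We set
\[
\ell(Q)=70r(Q),\qquad m(Q)=\mu(Q),\qquad h(Q)=\sup_{30B(Q)}u.
\]
By (2) and the choice of $A_0$, for every cell $Q$ and $0<t\le1$,
\begin{equation}\label{eq:small}
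\mu(\{x\in Q:\dist(x,W\setminus Q)<t\ell(Q)\})+\mu(\{x\notin Q:\dist(x,Q)<t\ell(Q)\})\lesssim t^{1/2}m(Q).
\end{equation}
Let $\rho(Q)$ be the radius of a well of mass $m(Q)$ and height $h(Q)$. Our basic quantity is the logarithmic density of that well:
\[
\rho(Q)^{n-2}=\frac{m(Q)}{h(Q)},\qquad Y(Q)=\log\frac{m(Q)}{\rho(Q)^d}.
\]
The identities \eqref{eq:X} apply to $Y(Q)$. Using $\rho(Q)$ in place of $\ell(Q)$ is what allows us to dispense with a capacity density condition.

\begin{lemma}[Basic estimates]\label{lem:basic}
Almost every point of $W$ belongs to a cell. Let $Q$ be a cell, write $\ell,m,h,\rho$ for its parameters, and let $x\in Q$.
\begin{enumerate}
\item[(i)] We have $\mu(B(x,\ell))\lesssim m$ and $m\ell^{2-n}\lesssim h\simeq\bar u(x,\ell)$. In particular, $\rho\lesssim\ell$.
\item[(ii)] There is $r\simeq\rho$ such that $\bar u(x,r)/r^a\gtrsim e^{Y(Q)}$.
\item[(iii)] The children $Q'$ of $Q$ cover almost all of $Q$ and satisfy $\ell(Q')\le\ell/5000$. With $\delta=1/(n+2)$,
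\[
\sum_{Q'}\bigl(m(Q')/m\bigr)^{1-\delta}\lesssim1.
\]
\item[(iv)] If $x$ belongs to the child $Q'$ and $\ell(Q')\le r\le\ell$, then
\[
\bar u(x,r)-\bar u(x,\ell(Q'))\lesssim(r/\ell)^3\,m\ell^{2-n}.
\]
Moreover, $1\le h/h(Q')\lesssim m/m(Q')$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $B(x,\ell)\subset100B(Q)$ and $30B(Q)\subset B(x,9\ell/10)$. So doubling gives the first bound in (i), and \eqref{eq:poisson} gives $h\lesssim\bar u(x,\ell)$. By \eqref{eq:jensen}, $m\ell^{2-n}\lesssim\bar u(z_Q,29r(Q))\le h$, and
\begin{equation}\label{eq:drop}
\bar u(x,\ell)\le\bar u(x,r)+Cmr^{2-n}\qquad(0<r\le\ell).
\end{equation}
Taking $r=r(Q)$, we get $\bar u(x,\ell)\lesssim h$, which completes (i). Taking instead $r=\min(\ell,C'\rho)$ with $C'$ large, we get $\bar u(x,r)\gtrsim h$. This proves (ii), since $e^{Y(Q)}=h/\rho^a$.

Let $Q\in\mathcal D_k$. Suppose that $R\in\mathcal D_{k+j}$ is contained in $Q$ and that there is no cell strictly between $R$ and $Q$. Then \eqref{eq:nondoubling} gives
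\begin{equation}\label{eq:chain}
\mu(100B(R))\lesssim A_0^{-(n+1)j}m.
\end{equation}
At most $CA_0^{nj}$ members of $\mathcal D_{k+j}$ lie in $Q$, and $(n+1)(1-\delta)>n$. This yields (iii). The same count, started from $\mathcal D_0$, shows that almost every point belongs to a cell.

For $\ell(Q')\le t\le\ell$, apply \eqref{eq:chain} to the last set $R$ in the chain from $Q$ to $Q'$ with $70r(R)\ge t$. We obtain $\mu(B(x,t))\lesssim(t/\ell)^{n+1}m$, and the first part of (iv) follows from \eqref{eq:jensen}. With $r=\ell$ and (i), it gives
\[
h\lesssim h(Q')+m\ell^{2-n}\lesssim h(Q')\,m/m(Q').
\]
Finally, $h(Q')\le h$ because $30B(Q')\subset30B(Q)$.
\end{proof}

For a cell $Q$, let $\PP_Q=\mu|_Q/m(Q)$. Almost every $x\in Q$ lies in a sequence of cells $Q=Q_0\supset Q_1\supset\cdots$, each a child of the preceding one. Let $\FF_k$ be the $\sigma$-algebra generated by $Q_k$, and put
\[
Y_k=Y(Q_k),\qquad G_k=\log\frac{\bar u(x,\ell(Q_k))}{\ell(Q_k)^a},\qquad\xi_k=\log\frac{m(Q_k)}{m(Q_{k+1})}.
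\]
By Lemma \ref{lem:basic} and \eqref{eq:X},
\begin{equation}\label{eq:increments}
\E[e^{\delta\xi_k}\mid\FF_k]\lesssim1,\qquad|Y_{k+1}-Y_k|\lesssim1+\xi_k,\qquad G_{k+1}-G_k\ge-C-\xi_k.
\end{equation}
We call a cell $Q$ \emph{lean} if $\rho(Q)<p_0\ell(Q)$, and \emph{fat} otherwise. The constant $p_0=p_0(n)$ is fixed in the next lemma. By Lemma \ref{lem:basic}(i),
\begin{equation}\label{eq:GY}
G_k\le Y_k+C\ \text{ always},\qquad Y_k\le G_k+C\ \text{ if $Q_k$ is fat}.
\end{equation}

\begin{lemma}[Lean cells]\label{lem:lean}
If $p_0$ is small enough, the following holds. If $Q_k$ is lean, then $G_{k+1}\ge G_k+1$. If $Q_0,\dots,Q_{k-1}$ are all lean, then $Y_k\ge Y_0-C$.
\end{lemma}

\begin{proof}
Put $\bar u_k=\bar u(x,\ell(Q_k))$ and
\[
\pi_k=\frac{m(Q_k)\ell(Q_k)^{2-n}}{\bar u_k}\simeq\Bigl(\frac{\rho(Q_k)}{\ell(Q_k)}\Bigr)^{n-2}\lesssim1.
\]
Suppose that $Q_k$ is lean, so that $\pi_k$ is small. By Lemma \ref{lem:basic}(iv), $0\le\log(\bar u_k/\bar u_{k+1})\le C\pi_k$. Hence $G_{k+1}-G_k\ge\log5000-C\pi_k\ge1$.

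The quantity
\[
\widehat Y_k=\frac d{n-2}\log\bar u_k-\frac a{n-2}\log m(Q_k)+\sqrt{\pi_k}
\]
differs from $Y_k$ by a bounded amount. So it suffices to show that $\widehat Y_{k+1}\ge\widehat Y_k$ whenever $Q_k$ is lean. If $m(Q_{k+1})\le m(Q_k)/2$, then
\[
\widehat Y_{k+1}-\widehat Y_k\ge-C\pi_k+\frac{\log2}{n-2}-\sqrt{\pi_k}\ge0.
\]
Otherwise $\pi_{k+1}\ge4\pi_k$, and $\widehat Y_{k+1}-\widehat Y_k\ge-C\pi_k+\sqrt{\pi_k}\ge0$.
\end{proof}

The next lemma is where the strict inequality $d>n-1$ is used.

\begin{lemma}[Upward fluctuations]\label{lem:hopf}
For every $\Lambda>0$ there are an integer $\tau$ and a number $\eta>0$, depending only on $n$ and $\Lambda$, such that every fat cell $Q$ satisfies
\[
\PP_Q\Bigl(\max_{k\le\tau}Y_k\ge Y_0+\Lambda\Bigr)\ge\eta.
\]
\end{lemma}

\begin{proof}
Rescale so that $\ell(Q)=h(Q)=1$. This shifts $Y$ by a constant. Since $Q$ is fat, $m(Q)\simeq1$ and $|Y_0|\le C$. By \eqref{eq:small}, there is a ball $B_0=B(x_0,s)$ with $s\simeq1$, $\mu(B_0)\gtrsim1$ and $W\cap10B_0\subset Q$. By \eqref{eq:jensen}, there is $y\in\partial B(x_0,2s)$ with $u(y)\gtrsim1$. For $0<r<s$, let
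\[
E_r=\{x\in Q:\bar u(x,r)>c_2r\}.
\]
We claim that $\mu(E_r)\gtrsim r^{n-1}$ if $c_2$ is small enough.

Consider the closed set $F=\{x\in W:\bar u(x,r)\le c_2r\}$. If $F\cap B_0=\emptyset$, the claim is clear. Otherwise, let $x$ be a point of $F$ nearest to $y$. Then $|x-y|\le3s$, and the ball $B'=B(y,|x-y|)$ meets $W$ only in $E_r$. Thus $v=u+U^{\mu|_{E_r}}$ is nonnegative and subharmonic in $\R^n$, and harmonic in $B'$. Also $v(y)\gtrsim1$. We have
\[
\sup_{B(x,r/2)}v\gtrsim r.
\]
Indeed, this is trivial if $|x-y|<r/2$. If not, apply Harnack's inequality in $B'$ at the point of the segment $[x,y]$ at distance $r/4$ from $x$. By \eqref{eq:poisson}, there is $c_3>0$, independent of $c_2$, such that
\[
c_3r\le\bar v(x,r)\le\bar u(x,r)+r^{2-n}\mu(E_r)\le c_2r+r^{2-n}\mu(E_r).
\]
The claim follows with $c_2=c_3/2$.

For almost every $x\in E_r$ there is $k\le\log(1/r)$ with $\ell(Q_{k+1})\le r\le\ell(Q_k)$. By Lemma \ref{lem:basic}(i),(iv) and \eqref{eq:GY},
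\[
c_2r^{1-a}\le\frac{\bar u(x,r)}{r^a}\le e^{G_{k+1}}+Ce^{G_k}\lesssim e^{\max(Y_k,Y_{k+1})}.
\]
Since $a>1$, it remains to choose $r$ small in terms of $\Lambda$.
\end{proof}

A \emph{stopping family} for a cell $Q$ is the set $\mathcal S$ of possible values of $Q_\tau$, where $\tau$ is a bounded stopping time for $(\FF_k)$. Its members are disjoint and cover almost all of $Q$. The main result of this section is the following.

\begin{lemma}[A generator from a fat cell]\label{lem:cellgen}
Let $\mathcal S\ne\{Q\}$ be a stopping family for a fat cell $Q$. There are a generator, a number $\theta\in(0,1]$ with $\theta\gtrsim1$, and a cell $S_j\in\mathcal S\cup\{Q\}$ for each index $j$ of the generator, such that
\begin{equation}\label{eq:groups}
\sum_{j:S_j=S}m_j=\theta\,\frac{m(S)}{m(Q)}\qquad(S\in\mathcal S).
\end{equation}
Moreover, the numbers $\zeta_j=\log\frac{m(S_j)}{m(Q)m_j}$ are nonnegative, and
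\begin{equation}\label{eq:genbounds}
\sum_jm_je^{(1-q)\zeta_j}\lesssim1,\qquad
\log\frac{m_j}{\rho_j^d}\le Y(S_j)-Y(Q)+2\zeta_j+C,\qquad
\rho_j\lesssim\frac{\ell(S_j)}{\ell(Q)}.
\end{equation}
\end{lemma}

\begin{proof}
Rescale so that $B(Q)=B(0,1)$ and $h(Q)=1$. Then $m(Q)\simeq1$. Let $v$ be the function in Lemma \ref{lem:local}. Its Riesz measure $\mu_v$ equals $\mu$ in $B(0,29)$, is carried by $\overline B(0,30)$, and has total mass $m_*=29^{n-2}\kappa_0$.

For a cell $S$, consider the open set
\[
O_S=\bigl\{y\in\R^n:\dist(y,S)<\min\bigl(r(S)/2,\ \dist(y,W\setminus S)\bigr)\bigr\}.
\]
The sets $O_S$, $S\in\mathcal S$, are disjoint and lie in $O_Q\subset B(0,57/2)$. Each $O_S$ meets $W$ only in $S$, and $v=u\le h(S)$ on it. By the triangle inequality,
\begin{align*}
\dist(x,O_S^c)&\ge\tfrac12\min\bigl(r(S),\dist(x,W\setminus S)\bigr)&&\text{for }x\in S,\\
\dist(x,O_Q)&\ge\tfrac12\dist(x,Q)&&\text{for }x\in W\setminus Q.
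\end{align*}
By \eqref{eq:small}, it follows that $\mu_v(O_S)=m(S)$, and that $\mu_v$ satisfies \eqref{eq:smallO} in $O_S$ with $R=\ell(S)$ and $\Lambda\lesssim m(S)$. It also satisfies \eqref{eq:smallO} in
\[
O_*=B(0,40)\setminus\overline{O_Q},
\]
with $R=40$ and $\Lambda\lesssim1$. Together, $O_*$ and the sets $O_S$, $S\in\mathcal S$, carry $\mu_v$.

Apply Lemma \ref{lem:convert} to $v$ in each of these disjoint open sets. Each application changes $v$ only in its own set, up to a Lebesgue null set. So if we make all the replacements of Riesz measure at once, we obtain a function $v'\in\UU$ which has all the resulting wells and equals $v$ for $|x|>40$. Since $40/29<3/2$, the function $g=\kappa_0^{-1}v'(29\,\cdot)$ is a generator.

Put $S_j=S$ if the $j$-th well comes from $O_S$, and $S_j=Q$ if it comes from $O_*$. Then \eqref{eq:groups} holds with $\theta=m(Q)/m_*$, and hence $\zeta_j\ge0$. The bound on $\rho_j$ is clear. By Lemma \ref{lem:convert},
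\[
h_j\lesssim h(S_j),\qquad\sum_{j:S_j=S}m_j^q\lesssim m(S)^q\quad(S\in\mathcal S\cup\{Q\}).
\]
Multiplying the last inequality by $m(S)^{1-q}$ and summing over $S$, we obtain the first bound in \eqref{eq:genbounds}. The second follows from the estimate for $h_j$ and from \eqref{eq:X}, because $a/(n-2)\le2$.
\end{proof}

\section{The submartingale and the singularity of harmonic measure}\label{sec:sub}

For a cell $Q$, define
\[
Z(Q)=\inf_{\mathcal S}\sum_{S\in\mathcal S}\frac{m(S)}{m(Q)}\,Y(S),
\]
where the infimum is taken over all stopping families for $Q$. The sums converge absolutely by \eqref{eq:increments}.

\begin{lemma}[Key lemma]\label{lem:key}
Every cell $Q$ satisfies
\[
Y(Q)-C\le Z(Q)\le Y(Q),
\]
and $Z_k=Z(Q_k)$ is a submartingale under $\PP_Q$.
\end{lemma}

\begin{proof}
The upper bound comes from $\mathcal S=\{Q\}$. For the lower bound, suppose first that $Q$ is fat and $\mathcal S\ne\{Q\}$. The generator of Lemma \ref{lem:cellgen} satisfies
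\begin{equation}\label{eq:info}
\log\frac1{m_j}=\log\frac{m(Q)}{m(S_j)}+\zeta_j.
\end{equation}
The right side has finite mean, by \eqref{eq:increments} and \eqref{eq:genbounds}. So Lemma \ref{lem:extremal} applies and gives
\[
0\le\E X\le\theta\sum_{S\in\mathcal S}\frac{m(S)}{m(Q)}\bigl(Y(S)-Y(Q)\bigr)+C.
\]
Since $\theta\gtrsim1$, this proves the lower bound for fat cells.

Now let $Q$ be any cell and $\tau$ a bounded stopping time. Let $\tau'$ be the minimum of $\tau$ and the first time at which $Q_k$ is fat. By the case just treated, $\E Y_\tau\ge\E Y_{\tau'}-C$. By Lemma \ref{lem:lean}, $Y_{\tau'}\ge Y_0-C$. This proves the lower bound in general.

Finally, choose almost optimal stopping families for finitely many children of $Q$, and stop at once in the other children, where $Y\le Z+C$. This gives a stopping family for $Q$. The total mass of the other children can be made arbitrarily small, so $Z(Q)\le\sum_{Q'}\frac{m(Q')}{m(Q)}Z(Q')$.
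\end{proof}

Consider the Doob decomposition under $\PP_Q$,
\[
Z_k=Z_0+M_k+D_k,\qquad M_0=D_0=0.
\]
Here $M_k$ is a martingale, and $D_k$ is predictable and nondecreasing. Let $V_k$ be as in Lemma \ref{lem:mart}. By Lemma \ref{lem:key} and \eqref{eq:increments},
\begin{equation}\label{eq:doob}
D_{k+1}-D_k\le C,\qquad V_{k+1}-V_k\le C,\qquad\E[e^{c|M_{k+1}-M_k|}\mid\FF_k]\le C.
\end{equation}
By Lemma \ref{lem:mart}(i), almost surely $M_k=o(k)$, and $\sum_{j<k}\xi_j\le Ck$ for large $k$. Also $\rho(Q_k)\lesssim\ell(Q_k)$ and $\rho(Q_k)^{n-2}\ge m(Q_k)/h(Q)$. So almost surely
\begin{equation}\label{eq:time}
k\le\log\frac1{\rho(Q_k)}\le Ck\qquad\text{for all large }k.
\end{equation}

Let $N_k$ be the number of fat cells among $Q_0,\dots,Q_{k-1}$, and put
\[
\gamma(x)=\limsup_{r\to0}\frac{\log(\bar u(x,r)/r^a)}{\log(1/r)}.
\]

\begin{lemma}\label{lem:freq}
There is $\varepsilon_0=\varepsilon_0(n)>0$ such that, if $0\le\varepsilon\le\varepsilon_0$, then at almost every $x\in Q$ with $\gamma(x)\le\varepsilon$ we have
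\[
\limsup_{k\to\infty}\frac{D_k}k\le C\varepsilon,\qquad\liminf_{k\to\infty}\frac{N_k}k\ge c.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}(ii) and \eqref{eq:time}, $Y_k\le C\varepsilon k+o(k)$. Since $Z_k\le Y_k$ and $M_k=o(k)$, the first bound follows. For the second, \eqref{eq:GY}, Lemma \ref{lem:lean}, \eqref{eq:increments} and Lemma \ref{lem:mart}(i) give
\[
C\varepsilon k+o(k)\ge G_k-G_0\ge(k-N_k)-\sum_{\substack{j<k\\Q_j\text{ fat}}}(C+\xi_j)\ge k-CN_k-o(k).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:lower}
There is $c_*=c_*(n)>0$ such that every $u\in\UU$, with Riesz measure $\mu$, satisfies
\[
\limsup_{r\to0}\frac{\log(\bar u(x,r)/r^a)}{\psi(r)}\ge c_*\qquad\text{for $\mu$-a.e. }x.
\]
\end{theorem}

\begin{proof}
The upper limit is infinite if $\gamma(x)>0$. So it suffices to consider the points of a fixed cell $Q$ at which $\gamma\le0$.

By Lemmas \ref{lem:hopf} and \ref{lem:key}, there are $\tau$ and $\eta$, depending only on $n$, with the following property. Whenever $Q_j$ is fat, the conditional probability given $\FF_j$ that $\max_{i\le\tau}(Z_{j+i}-Z_j)\ge2$ is at least $\eta$. On this event, either $D_{j+\tau}-D_j\ge1$ or $\max_{i\le\tau}(M_{j+i}-M_j)\ge1$. By the inequalities of Markov and Kolmogorov,
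\[
\E\bigl[(D_{j+\tau}-D_j)+(V_{j+\tau}-V_j)\mid\FF_j\bigr]\ge\eta\,\mathbf 1_{\{Q_j\text{ fat}\}}.
\]
We sum over $j<k$ and use Lemma \ref{lem:mart}(i) and \eqref{eq:doob}. Almost surely,
\[
\tau(D_k+V_k)\ge\eta N_k-o(k).
\]
By Lemma \ref{lem:freq} with $\varepsilon=0$, it follows that $\liminf V_k/k\ge c$ at almost every point where $\gamma\le0$. There, Lemma \ref{lem:mart}(ii) gives
\[
Y_k\ge Z_0+M_k\ge c\sqrt{k\log\log k}\qquad\text{for infinitely many }k.
\]
Let $r_k\simeq\rho(Q_k)$ be the radius given by Lemma \ref{lem:basic}(ii). By \eqref{eq:time}, $r_k\to0$ and $\psi(r_k)\lesssim\sqrt{k\log\log k}$ for large $k$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $c=c_*/2$, and let $u\in\UU$ and $B$ be given by Lemma \ref{lem:local}. Suppose that $x\in B$, that $u(x)=0$, and that $\omega(B(x,t))=O(\varphi_c(t))$ as $t\to0$. The function $t^{a/2}e^{c\psi(t)}$ is increasing for small $t$, so \eqref{eq:jensen} gives $\bar u(x,r)=O(r^ae^{c\psi(r)})$. By Theorem \ref{thm:lower}, such points form an $\omega$-null set. Covering $\partial\Omega$ by countably many balls $B$, we find that $\omega$ is carried by the Borel set
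\[
F=\Bigl\{x:\limsup_{r\to0}\frac{\omega(B(x,r))}{\varphi_c(r)}=\infty\Bigr\}.
\]
For small $r$ we have $\varphi_c(10r)\lesssim\varphi_c(r)$. Hence the $5r$-covering lemma gives $\HH^{\varphi_c}(F)\lesssim1/\Lambda$ for every $\Lambda>0$.
\end{proof}

\section{The main construction}\label{sec:main}

We first produce generators which, with a definite probability, go down about $L$ scales, and whose loss relative to the exponent $d$ is bounded independently of $L$.

\begin{lemma}[Almost extremal generators]\label{lem:good}
For every sufficiently large integer $L$ there is a generator such that
\[
\E e^{X/L}\le e^{C/L},\qquad\PP(T\ge L)\ge c,\qquad\PP(T\ge CL)\le e^{-L}.
\]
\end{lemma}

\begin{proof}
Let $0<\varepsilon\le\min(\varepsilon_0,1/2)$. By the definition of $d$, there is a domain with $\dim_\HH\omega>d-\varepsilon$. So on a set of positive harmonic measure, $\omega(B(x,r))\le r^{d-\varepsilon}$ for all small $r$. By Lemma \ref{lem:local} and \eqref{eq:jensen}, there are a function $u\in\UU$ and a cell of its lattice in which $\gamma\le\varepsilon$ on a set of positive measure. At almost every point of that set, Lemmas \ref{lem:mart}(i) and \ref{lem:freq} give
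\[
\sum_{j<k}\E[D_{j+L}-D_j\mid\FF_j]\le LD_{k+L}+o(k)\le CL\varepsilon k+o(k),\qquad N_k\ge ck-o(k).
\]
If $\varepsilon L$ is small enough, one of the terms of the sum for which $Q_j$ is fat must be at most $1$. Call that cell $Q$, and restart the process from it. Then $\E_QD_L\le1$.

By \eqref{eq:doob}, $D_L\le CL$, and so $e^{4D_L/L}\le1+CD_L/L$. Again by \eqref{eq:doob}, $\E[e^{s(M_{k+1}-M_k)}\mid\FF_k]\le e^{Cs^2}$ for small $s$. Therefore
\[
\E_Qe^{4D_L/L}\le e^{C/L},\qquad\E_Qe^{4M_L/L}\le e^{C/L}.
\]
By Lemma \ref{lem:key}, $Y_L-Y_0\le M_L+D_L+C$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:expY}
\E_Qe^{2(Y_L-Y_0)/L}\le e^{C/L}.
\end{equation}

Apply Lemma \ref{lem:cellgen} to $Q$, with the constant stopping time $L$. The random cell $S_j$ is distributed as $Q_L$ with probability $\theta$, and equals $Q$ otherwise. By \eqref{eq:genbounds} and Jensen's inequality, $\E e^{4\zeta_j/L}\le e^{C/L}$. Using \eqref{eq:genbounds} and \eqref{eq:expY}, we obtain
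\[
\E e^{X/L}\le e^{C/L}\bigl(\E e^{2(Y(S_j)-Y(Q))/L}\bigr)^{1/2}\bigl(\E e^{4\zeta_j/L}\bigr)^{1/2}\le e^{C'/L}.
\]
With probability at least $\theta$ we have $\rho_j\lesssim5000^{-L}$, and then $T\ge L$. Finally, $T\le\log(1/m_j)$. So \eqref{eq:info}, \eqref{eq:increments} and \eqref{eq:genbounds} give $\E e^{sT}\le C^L$ for $s=\frac12\min(\delta,1-q)$. The last assertion follows by Markov's inequality.
\end{proof}

For large $i$ and $2^{i-1}<k\le2^i$, let $g_k$ be the generator of Lemma \ref{lem:good} with
\[
L=L_i=\lfloor2^i/\log i\rfloor.
\]
For the finitely many remaining $k$, use any one of these generators. Let $E$ and $\nu$ be the set and the measure constructed from this sequence in Section \ref{sec:basic}.

\begin{lemma}\label{lem:upper}
There is $C^*=C^*(n)$ such that, for $\nu$-a.e.\ $x$, we have $\nu(B(x,r))\le\varphi_{C^*}(r)$ for all small $r$. In particular, $\nu\ll\HH^{\varphi_{C^*}}$.
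\end{lemma}

\begin{proof}
In the block $2^{i-1}\le k\le2^i$, the process $\exp\bigl(L_i^{-1}\sum_{2^{i-1}<l\le k}(X_l-C)\bigr)$ is a nonnegative supermartingale starting at $1$. By the maximal inequality,
\[
\PP\Bigl(\max_{2^{i-1}<k\le2^i}\ \sum_{2^{i-1}<l\le k}(X_l-C)\ge2^{i+1}\Bigr)\le e^{-2^{i+1}/L_i}\le i^{-2}.
\]
The probability that $T_k\ge CL_i$ for some $k$ in the block is at most $2^ie^{-L_i}$. By Hoeffding's inequality, with probability at least $1-e^{-c2^i}$, a fixed proportion of the indices $k$ in the block satisfy $T_k\ge L_i$. The Borel--Cantelli lemma now shows that almost surely, for all large $k$,
\[
X_1+\dots+X_k\le Ck,\qquad T_{k+1}\le Ck,\qquad t_k\ge\frac{ck^2}{\log\log k}.
\]
If $t_k\le\log\frac1{2r}\le t_{k+1}$, the last inequality gives $\psi(r)\gtrsim k$. So by \eqref{eq:density},
\[
\log\frac{\nu(B(x,r))}{r^d}\lesssim k\lesssim\psi(r).
\]
Absolute continuity follows from the mass distribution principle.
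\end{proof}

The set $E$ need not be closed, since a generator may have infinitely many wells. It remains to pass to a compact subset without creating a singular part.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Set $b_0=1$. Inductively, choose a finite set $I_k$ of indices of $g_k$ such that
\[
\sum_{j\notin I_k}m_j\le\frac{4^{-k}}{b_{k-1}},
\]
and put $b_k=b_{k-1}\,\#I_k$. Let $K\subset E$ consist of the points whose $k$-th index belongs to $I_k$ for every $k$. Then $K$ is compact and totally disconnected, so its complement is a domain. Since $\nu(K)\ge2/3$ and $U^\nu\le1$, it is not polar. By Lemmas \ref{lem:bal} and \ref{lem:upper}, it suffices to prove that $e_K\ll\nu$.

Fix $k$, and let $\nu'$ and $K'$ be the measure and the compact set defined in the same way by $g_{k+1},g_{k+2},\dots$ and $I_{k+1},I_{k+2},\dots$. Then $\nu'(K')\ge1-4^{-k}/b_k$. By Lemmas \ref{lem:iterate} and \ref{lem:bal},
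\[
e_{K'}=\nu'|_{K'}+\lambda,\qquad\lambda\ge0,\qquad|\lambda|\le4^{-k}/b_k.
\]
The set $K$ is the union of the $b_k$ sets $f_w(K')$, where $w\in I_1\times\dots\times I_k$. Lemma \ref{lem:bal}, applied to the measure $e_K$, shows that $e_K|_{f_w(K')}\le e_{f_w(K')}$. Hence, by scaling,
\[
e_K\le\sum_w\rho_w^{n-2}(f_w)_*e_{K'}\le\sum_w(f_w)_*\nu'+\sum_w(f_w)_*\lambda.
\]
The first sum on the right is absolutely continuous with respect to $\nu$, because $(f_w)_*\nu'=m_w^{-1}\nu|_{B_w}$. The second has mass at most $4^{-k}$. As $k$ is arbitrary, $e_K\ll\nu$.
\end{proof}

\end{document}
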